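\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{CP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Type I estimates of all orders]{Type I estimates of all orders for the scalar curvature of the K\"ahler-Ricci flow}
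\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler manifold, all time derivatives of the scalar curvature, and their gradients, satisfy Type I bounds. The constants depend only on the dimension $n$ and the order of the derivative. At order zero the bound is effective: near the singular time $T$ we have $(T-t)|R|\le (n+1)^{cn}$ for an absolute constant $c$, and examples show that the best constant grows at least exponentially in $n$. The same holds for the rescaled diameters of the fibres. The proofs rest on a decay estimate for $1$-forms along the Ricci flow and on a lower bound of optimal order for Perelman's entropy.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Hamilton's Ricci flow \cite{Ham} preserves the K\"ahler condition. The analytic minimal model program of Song and Tian \cite{ST} predicts that each finite time singularity of the K\"ahler-Ricci flow performs a step of the minimal model program. To study such a singularity one needs estimates at its parabolic scale. For the full curvature tensor these fail, already on Fano manifolds \cite{LTZ}, so Shi's derivative estimates \cite{Shi} do not give Type I bounds. This paper shows that the scalar curvature nevertheless has Type I derivatives of all orders in time.

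Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, and let $\omega(t)$ be the maximal solution of
\begin{equation}\label{krf}
\frac{\partial\omega}{\partial t}=-\ric(\omega),\qquad \omega(0)=\omega_0,\qquad 0\le t<T.
\end{equation}
We always assume $T<\infty$. There are a surjective holomorphic map with connected fibres onto a normal compact K\"ahler space, and a K\"ahler form $\theta_Y$ on that space, such that
\begin{equation}\label{contr}
\Phi:X\to Y,\qquad \theta:=\Phi^*\theta_Y\in[\omega_0]-2\pi Tc_1(X).
\end{equation}
For rational classes this is Kawamata's base point free theorem. In general it is a theorem of Hacon and Xie \cite[Theorem 1.4]{HX}, which we use only through \eqref{contr}.

We recall the earlier work on the scalar curvature $R$. When $Y$ is a point, Perelman proved that $(T-t)|R|$ and $(T-t)^{-1/2}\diam X$ are bounded (cf. \cite{SeT}), and Tian and Zhang \cite{TZ} proved an $L^4$ bound for the Ricci curvature. Jian, Song and Tian \cite{JST} conjectured that Perelman's bounds hold for every finite time solution, with the fibres of $\Phi$ in place of $X$. Their main theorem gives, for rational classes,
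\[
(T-t)|R(x,t)|\le C\Big(1+\frac{d_t^2(x,p)}{T-t}\Big),
\]
where $p$ is a Ricci vertex, that is, a minimum point of a Ricci potential. Jian and Song \cite{JS1,JS2} then proved the full conjecture. Their constants depend on $X$ and $\omega_0$ and come from a compactness argument. For smooth K\"ahler-Ricci shrinkers, scalar curvature bounds depending only on $n$ are due to Guo, Phong, Song and Sturm \cite{GPSS} in the compact case and to Li and Zhang \cite{LZ} in general.

\subsection{The higher order estimates}

Our main result is the following. Time derivatives are taken at a fixed point of $X$.

\begin{theorem}\label{main1}
For every solution of \eqref{krf} there is $t_*<T$ such that, for all $(x,t)\in X\times[t_*,T)$ and all integers $k\ge0$,
\begin{equation}\label{m1}
|\partial_t^kR|+(T-t)^{1/2}\,|\nabla\partial_t^kR|\le\frac{C(n,k)}{(T-t)^{k+1}}.
\end{equation}
Moreover, for every $1\le p<\infty$,
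\begin{equation}\label{m2}
\int_{B(x,t,\sqrt{T-t})}|\partial_t^k\ric|^p\,dV_{g(t)}\le C(n,k,p)\,(T-t)^{n-(k+1)p}.
\end{equation}
The constants depend only on the indicated numbers.
\end{theorem}

Only $t_*$ depends on the flow, and it must, since $\omega_0$ is arbitrary. In particular \eqref{m1} and \eqref{m2} hold on all of $[0,T)$ with constants depending also on $\omega_0$. Since $\partial_t\ric=\ddbar R$, the estimate \eqref{m2} controls the complex Hessian of each $\partial_t^kR$.

\subsection{The size of the constant and the distance estimate}

Put
\[
\Lambda=\limsup_{t\to T}\,(T-t)\sup_X|R|,\qquad
\cD=\limsup_{t\to T}\,\sup_{y\in Y}\frac{\diam(\Phi^{-1}(y),g(t))^2}{T-t},
\]
where diameters are measured in the ambient space $(X,g(t))$.

\begin{theorem}\label{main2}
There is an absolute constant $c$ such that every solution of \eqref{krf} satisfies
\[
\Lambda\le(n+1)^{cn},\qquad \cD\le16\big(\sqrt n+\sqrt\Lambda\big)^2 .
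\]
In every dimension there is a solution with
\[
\Lambda\ge2^{n/6-10}\,n,\qquad \cD\ge2^{n/6-4}\,n .
\]
\end{theorem}

Thus the logarithms of the best constants are determined up to a factor $O(\log n)$. We do not close this gap; see Section \ref{further}.

\subsection{The entropy estimate}

Let $\mu_\infty=\lim_{t\to T}\mu(g(t),T-t)$, where $\mu$ is Perelman's functional, and put $\kappa=n(n+1)(n+2)/2$.

\begin{theorem}\label{main3}
Every solution of \eqref{krf} satisfies
\[
\mu_\infty\ge-n-\log\big((n+1)!\,\kappa^{n+1}\big)\ge-8n\log(n+1).
\]
In every dimension there is a solution with $\mu_\infty\le-n-\log\frac{n!}{n+1}$, so the order $n\log n$ is optimal.
\end{theorem}

The idea of measuring $d^c$ of a Ricci potential modulo closed forms, in $L^2$ of a conjugate heat measure, is due to Jian and Song \cite{JS1}. Li and Zhang \cite{LZ} adapted it to shrinkers by bounding the number of scales at which the resulting iteration fails to contract. We use both ideas. In place of the vanishing argument on limit shrinkers in \cite{JS1}, we prove a direct inequality, Lemma \ref{ell}. Its constants do not depend on the dimension, which leads to Theorem \ref{main2}. It also gives an almost sharp rate of decay below the Type I scale, where the curvature may be arbitrarily large, and this leads to Theorem \ref{main1}.

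\section{Applications}

The following statements are immediate from \eqref{m1}. The first extends Perelman's scalar curvature estimate to all orders.

\begin{corollary}
Let $\tilde\omega(s)\in2\pi c_1(X)$ solve $\partial_s\tilde\omega=\tilde\omega-\ric(\tilde\omega)$ on a Fano manifold. There is $s_*$ such that the scalar curvature of $\tilde\omega(s)$ satisfies
$|\partial_s^k\tilde R|+|\nabla\partial_s^k\tilde R|\le C(n,k)$ for all $s\ge s_*$ and $k\ge0$.
\end{corollary}

The second, obtained from the Arzel\`a-Ascoli theorem, says that scalar curvature cannot concentrate at the singular set of a Type I blow-up.

\begin{corollary}
Let $t_i\to T$, $\lambda_i=T-t_i$ and $x_i\in X$. A subsequence of the functions $s\mapsto\lambda_iR(x_i,t_i+\lambda_is)$ converges smoothly on compact subsets of $(-\infty,1)$. If $(X,\lambda_i^{-1}g(t_i),x_i)$ has a pointed Gromov-Hausdorff limit $Z$, then a subsequence of $\lambda_iR(\cdot,t_i)$ converges uniformly on bounded sets to a $C(n)$-Lipschitz function on $Z$.
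\end{corollary}

The rest of the paper is arranged as follows.

Sections \ref{back} and \ref{pot} fix notation, quote the results that we need and construct localized Ricci potentials.

Section \ref{ent} proves the entropy bound of Theorem \ref{main3}.

Section \ref{forms} proves the estimates for $1$-forms. It does not use the K\"ahler condition.

Section \ref{scal} proves the upper bounds in Theorem \ref{main2}, and Section \ref{high} proves Theorem \ref{main1}.

Section \ref{further} gives the examples and two questions.

\section{Background on entropy and heat kernels}\label{back}

\subsection{Notations and conventions}

Let $g=2\omega(\cdot,J\cdot)$. Then
\[
\partial_tg=-2\ric_g,\quad \Delta=\tr_\omega\ddbar,\quad R=\tr_\omega\ric(\omega),\quad dV=\frac{2^n\omega^n}{n!}.
\]
We write $\tau=T-t$, $\Box=\partial_t-\Delta$, $\tr=\tr_\omega$ and $d^c=\sqrt{-1}(\overline\partial-\partial)$. Thus $dd^c=2\ddbar$ and $|d^cu|=|\nabla u|$. The nonnegative Hodge Laplacian is $\Delta_d$. For a $2$-form, $|B|^2=\sum_{i<j}B_{ij}^2$ in an orthonormal frame. If a real $(1,1)$-form $B$ has eigenvalues $b_i$ with respect to $\omega$, then $4|B|^2=\sum b_i^2$. In particular
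\[
\Box R=2|\ric_g|^2=4|\ric(\omega)|^2,\qquad R\ge-C.
\]
Constants $C$ may depend on the flow, except in Section \ref{bdd} and Section \ref{high} or when their arguments are displayed.

\subsection{Entropy and conjugate heat measures}

For a probability measure $d\nu=(4\pi\sigma)^{-n}e^{-f}dV$, set
\[
\cW(\nu,\sigma)=\int_X\big(\sigma(R+|\nabla f|^2)+f-2n\big)\,d\nu,\qquad \mu(g,\sigma)=\inf_\nu\cW(\nu,\sigma).
\]
The infimum is attained by a smooth positive measure. The function $\mu(g,\sigma)+n\log\sigma$ is concave in $\sigma$, so $\mu$ is continuous in $\sigma$.

A conjugate heat flow is a family of probability measures $d\nu_t=u\,dV$ with $\partial_t(u\,dV)=-\Delta u\,dV$. It satisfies
\begin{equation}\label{dual}
\frac{d}{dt}\int_Xh\,d\nu_t=\int_X\Box h\,d\nu_t.
\end{equation}
By Perelman \cite{Per}, if $\partial_t\sigma=-1$ then
\begin{equation}\label{mono}
\frac{d}{dt}\cW(\nu_t,\sigma)=2\sigma\int_X\Big|\ric_g+\nabla^2f-\frac g{2\sigma}\Big|^2d\nu_t.
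\end{equation}
Hence $\mu(g(t),\sigma)$ is nondecreasing in $t$ when $t+\sigma$ is fixed.

Given a \emph{base point} $(x,t_1)$, we use the backward time $r=t_1-t$ and write
\[
d\nu_r=K(x,t_1;\cdot,t_1-r)\,dV=(4\pi r)^{-n}e^{-f}dV,\qquad \cS=\ric_g+\nabla^2f-\frac g{2r},
\]
where $K$ is the heat kernel. The symbol $\|\cdot\|$ denotes the $L^2(\nu_r)$ norm at time $t_1-r$. We have $\cW(\nu_r,r)\to0$ as $r\to0$, and (see \cite{HN} and \cite[Section 5]{Bam20})
\begin{equation}\label{Rav}
\int_Xf\,d\nu_r\le n,\qquad \int_XR\,d\nu_r\le\frac nr.
\end{equation}
The logarithmic Sobolev inequality of Hein and Naber \cite{HN} reads
\begin{equation}\label{lsi}
\int_X\phi^2\log\phi^2\,d\nu_r\le4r\|\nabla\phi\|^2\qquad\text{if }\|\phi\|=1.
\end{equation}

\subsection{Ricci flows with bounded scalar curvature}\label{bdd}

The curvature radius $r_{\Rm}(x,s)$ is the supremum of all $\rho$ such that $|\Rm|<\rho^{-2}$ on $B(x,s,\rho)$ at time $s$.

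\begin{proposition}\label{bam}
Let $g(s)$, $s\in[-4,0]$, be a Ricci flow on a closed manifold of real dimension $2n$ with $|R|\le A$ and $\mu(g(-4),\sigma)\ge-A$ for $0<\sigma\le8$. Put $\varrho=c\min\{1,r_{\Rm}\}$, with $c=c(n,A)$ small. Then for $s\in[-2,0]$ and $0<r\le1$ the following hold, with constants depending only on $n$, $A$ and $m$.
\begin{enumerate}
\item $C^{-1}r^n\le\vol B(x,s,\sqrt r)\le Cr^n$.
\item $\int_{B(x,s,\sqrt r)}\varrho^{-3}\,dV\le Cr^{n-3/2}$.
\item $K(x,s;y,s-r)\le Cr^{-n}\exp\big(-d^2_{s-r}(x,y)/(Cr)\big)$.
\item Let $\rho=\varrho(x,s)$. On $P(x,s)=B(x,s,\rho)\times[s-\rho^2,s]$ we have $|\nabla^m\Rm|\le C\rho^{-2-m}$ and $\varrho\ge C^{-1}\rho$, and the injectivity radius is at least $C^{-1}\rho$.
\end{enumerate}
\end{proposition}

Here (1) is due to Perelman \cite{Per} and Zhang \cite{Zh}, and (2) is a case of Bamler's integral bound for the curvature radius \cite[Theorem 1.7]{Bam18}. Item (3) is the Gaussian bound of Bamler and Zhang \cite{BZ}. Item (4) follows from their backward pseudolocality theorem \cite{BZ}, Shi's estimates and (1).

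For a base point $(x,s)$ with $s-r\ge-2$, take a maximal $\sqrt r/4$-separated set at time $s-r$. By (1) and a chain argument, at most $C^N$ of its points lie within distance $N\sqrt r$ of $x$. Summing (2) against (3) gives $\int\varrho^{-3}d\nu_r\le Cr^{-3/2}$. By H\"older's inequality,
\begin{equation}\label{rhoint}
\|\varrho^{-a}\|_{L^p(\nu_r)}\le Cr^{-a/2}\qquad\text{if }p\ge1,\ 0<ap\le3.
\end{equation}

\section{Ricci potentials and basic estimates}\label{pot}

Let $\beta=\omega-\tau\ric(\omega)$. Since $\partial_t\ric(\omega)=\ddbar R$, we have
\begin{equation}\label{beta}
\partial_t\beta=\ddbar\,\tr\beta,\qquad \Box(\tau^2R)=4|\beta|^2-n.
\end{equation}
Write $\beta(0)=\theta+\ddbar w_0$ and put $w=w_0+\int_0^t\tr\beta$. Then $\beta=\theta+\ddbar w$ and $\Box w=\tr\theta$.

We use the parabolic Schwarz lemma in the form of \cite[Lemma 4.1]{JST} and \cite[Proposition 2.1]{JS1}. If $q$ is the trace of the pullback of a K\"ahler form on $Y$ in the class of $\theta_Y$, then
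\begin{equation}\label{schw}
0\le q\le C,\qquad \Box q\le C-C^{-1}|\nabla q|^2.
\end{equation}
We identify smooth functions on $Y$ with their pullbacks. By \eqref{schw}, they have bounded gradient and Laplacian along the flow.

The next lemma makes the contribution of $\theta$ negligible at small scales.

\begin{lemma}\label{loc}
Every point of $Y$ has a neighborhood $V'$ with the following property. There are a smooth function $W$ on $X\times[0,T)$ and a form $\theta'$ with
\[
\beta=\theta'+\ddbar W,\qquad \Box W=q:=\tr\theta',
\]
such that for all base points in $\Phi^{-1}(V')\times(0,T)$,
\begin{equation}\label{err}
\|\theta'\|^2\le Cr,\qquad \int_0^r\|\nabla q\|^2\le Cr.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth function on $Y$ that is a potential for $\theta_Y$ on a neighborhood $V$ of the point, and let $V'\Subset V$. Put $W=w+\rho$ and $\theta'=\theta-\ddbar\rho$. Then $\theta'$ vanishes over $V$ and $|\theta'|\le C$. For large $N$ the form $\theta_Y-N^{-1}\ddbar\rho$ is K\"ahler. Hence $q=Nq_1-(N-1)q_2$, where $q_1,q_2$ satisfy \eqref{schw}.

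Choose smooth $\zeta_1,\zeta_2:Y\to[0,1]$ with $\zeta_1=1$ outside $V$, $\zeta_2=1$ on the support of $\zeta_1$, and $\zeta_2=0$ on $V'$. By \eqref{dual}, $\int\zeta_2\,d\nu_r\le Cr$, which gives the first bound. By \eqref{schw} and the Cauchy-Schwarz inequality,
\[
\Box(\zeta_1^2q_i)\le C\zeta_2-C^{-1}\zeta_1^2|\nabla q_i|^2.
\]
So \eqref{dual} gives $\int_0^r\|\zeta_1\nabla q_i\|^2\le Cr$. As $\nabla q=\zeta_1\nabla q$, the second bound follows.
\end{proof}

\section{Entropy estimates}\label{ent}

We first prove a Moser-Trudinger inequality whose slope depends only on $n$, and then evaluate a free energy along a conjugate heat flow.

Let $\Omega$ be the probability measure proportional to $e^{-w_0/T}\omega_0^n$, so that $\ric(\Omega)=(\omega_0-\theta)/T$. We work with K\"ahler forms
\begin{equation}\label{chi}
\chi=\omega_0/T+m\theta=\ric(\Omega)+(m+1/T)\theta,\qquad m\ge0.
\end{equation}
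Write $\chi_\psi=\chi+\ddbar\psi$. Let $E$ be the Monge-Amp\`ere energy, defined on bounded $\chi$-plurisubharmonic functions by $E(0)=0$ and
\begin{equation}\label{cocycle}
E(\psi)-E(\phi)=\frac1{n+1}\sum_{j=0}^n\int_X(\psi-\phi)\,\chi_\psi^j\wedge\chi_\phi^{n-j}.
\end{equation}
It is increasing and concave, with differential $\chi_\psi^n$.

\subsection{A Moser-Trudinger inequality}

We need Takayama's extension \cite{Ta} of the theorem of Angehrn and Siu \cite{AS}.

\begin{theorem}[Takayama]\label{tak}
Let $M$ be a complex $n$-manifold with a smooth plurisubharmonic exhaustion, and let $L$ be a positive line bundle on $M$. For $l>n(n+1)/2$, a linear subsystem of $|(n+2)(K_M+lL)|$ defines an injective holomorphic immersion $M\to\PP^{2n+1}$.
\end{theorem}

\begin{lemma}\label{pole}
Let $0<\sigma_1<1/\kappa$. If $m$ is large, then for every $x\in X$ there is a $\chi$-plurisubharmonic function $\phi$, smooth away from $x$, with $\phi=\sigma_1\log|z|^2+O(1)$ in coordinates centered at $x$.
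\end{lemma}

\begin{proof}
Let $V\subset Y$ be the intersection of $Y$ with a small ball in a local embedding, so that $\theta=\ddbar\rho$ over $V$. Then $\Phi^{-1}(V)$ has a smooth plurisubharmonic exhaustion. The volume form $e^{-\rho/T}\Omega$ gives $-K_X$ a metric of curvature $\omega_0/T$ there. By Theorem \ref{tak} with $L=-K_X$, there are sections $s_0,\dots,s_{2n+1}$ of $-\kappa K_X$ over $V$ that define an injective immersion.

Fix $V'\Subset V$ and a cutoff $\zeta$ on $Y$, supported in $V$ and equal to $1$ near $\overline{V'}$. For $x\in\Phi^{-1}(V')$, make a unitary change of the sections so that $s_j(x)=0$ for $j\ge1$, and put $\ell=\log\sum_{j\ge1}|s_j|^2$. Then $\ell$ is smooth away from $x$, equals $\log|z|^2+O(1)$ near $x$, and satisfies $\ddbar\ell\ge-\kappa\omega_0/T$. On the support of $d\zeta$ it is bounded in $C^1$, uniformly in $x$. For $\phi=\sigma_1\zeta\ell$, the Cauchy-Schwarz inequality gives
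\[
\ddbar\phi\ge-\sigma_1\kappa\,\omega_0/T-(1-\sigma_1\kappa)\,\omega_0/T-C\theta.
\]
Finitely many sets $V'$ cover $Y$, so one value of $m$ works for all $x$.
\end{proof}

\begin{proposition}\label{mt}
Let $0<\sigma<1/\kappa$ and $M=(2\pi)^n\sigma^{n+1}/(n+1)$. If $m$ is large, then all smooth $\chi$-plurisubharmonic $\psi\le0$ satisfy
\begin{equation}\label{MT}
\log\int_Xe^{-\psi}\,\Omega\le C-\frac{E(\psi)}M.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to bound the integral over a neighborhood of each point $x$. Take $\sigma<\sigma_1<1/\kappa$ and $\phi$ as in Lemma \ref{pole}.

\emph{Step 1.} We place a large Fubini-Study ball at $x$, as in Witt Nystr\"om \cite{WN}. Let $\chi=\ddbar p$ on a coordinate ball $\{|z|<3\}$. Choose $N$ so that $\sigma\log(|z|^2+1)-N<\phi+p$ for $1\le|z|\le2$. Since $\sigma<\sigma_1$, there is $\rho>0$ with $\phi+p<\sigma\log|z|^2-N$ for $0<|z|\le\rho$. For $0<\delta\le1$ put
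\[
\tilde\phi=\max\{\phi,\ \sigma\log(|z|^2+\delta^2)-N-p\}\quad\text{on }\{|z|\le2\},
\]
and $\tilde\phi=\phi$ elsewhere. This is a continuous $\chi$-plurisubharmonic function. Adding a constant, we assume $\tilde\phi\ge0$. The coordinate $\xi=z/\delta$ identifies $\{|z|<\rho\}$ with a ball $\mathcal B\subset\mathbb C^n\subset\PP^n$, on which $\chi_{\tilde\phi}=\sigma\omega_{FS}$. Here $\omega_{FS}=\ddbar\log(1+|\xi|^2)$.

\emph{Step 2.} Define $\sigma'\in(0,\sigma)$ by $(n+1)/\sigma-n/\sigma'=1$. The convex function $Q(a)=\sigma\log(1+e^a)$ has slope $\sigma'$ at some $a_*$; let $Q_*$ be its tangent line there. Put $G_0=(Q_*-Q)(\log|\xi|^2)$ where $\log|\xi|^2\le a_*$, and $G_0=0$ elsewhere. Then $G_0\le0$ is $\sigma\omega_{FS}$-plurisubharmonic on $\PP^n$, and $G_0=\sigma'\log|\xi|^2+O(1)$ near $0$.

Let $G_y$ be its translate by a unitary map taking $0$ to $y$. Fix small balls $U'\Subset U$ about $0$. Then fix $\delta$ so small that $G_y$ has compact support in $\mathcal B$ for all $y\in U$.

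\emph{Step 3.} Let $v=\psi-\tilde\phi\le0$. For $y\in U$ let $v_y=\max\{v,G_y\}$ on $\mathcal B$, extended by zero to $X$ and to $\PP^n$. Then $v_y$ is bounded and $\sigma\omega_{FS}$-plurisubharmonic on $\PP^n$. On $X$, the function $\tilde\phi+v_y\ge\psi$ is $\chi$-plurisubharmonic. By \eqref{cocycle}, the energy of $v_y$ on $(\PP^n,\sigma\omega_{FS})$ is
\[
E_{\PP^n}(v_y)=E(\tilde\phi+v_y)-E(\tilde\phi)\ge E(\psi)-C.
\]
The Ding-Tian inequality \cite{DT} says that a K\"ahler-Einstein metric minimizes the Ding functional. It extends to bounded potentials by decreasing approximation. On $\PP^n$ it gives
\[
\int_{\PP^n}e^{-(n+1)v_y/\sigma}\omega_{FS}^n\le C\exp\Big(-\frac{n+1}{\sigma(2\pi\sigma)^n}E_{\PP^n}(v_y)\Big)\le Ce^{-E(\psi)/M}.
\]
For $\xi\in U'$, the set of $y\in U$ with $G_y(\xi)\le v(\xi)$ has measure at least $C^{-1}e^{nv(\xi)/\sigma'}$, and $v_y(\xi)=v(\xi)$ for such $y$. Integrating over $y\in U$ and using the definition of $\sigma'$, we get $\int_{U'}e^{-v}\omega_{FS}^n\le Ce^{-E(\psi)/M}$. Since $e^{-\psi}\le e^{-v}$, the proof is complete.
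\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main3}}

Fix $\sigma$, $M$ and $\chi$ as in Proposition \ref{mt}, and let $V=\int_X\chi^n$. Testing \eqref{MT} on negative constants shows that $M\le V$.

Fix $t_1\in(T/2,T)$ and put $\mu_1=\mu(g(t_1),T-t_1)$. Let $d\nu_t=(4\pi\tau)^{-n}e^{-f}dV$, $t\in[0,t_1]$, be the conjugate heat flow that attains $\mu_1$ at time $t_1$. By \eqref{mono}, $\cW(\nu_t,\tau)\le\mu_1$. By Yau's theorem \cite{Y} there is a smooth family $\psi=\psi_t$ with
\[
\chi_\psi^n=M\,d\nu_t+(V-M)\,\Omega.
\]
Define
\[
\mathcal H=\int_X\log\frac{d\nu_t}{\Omega}\,d\nu_t,\qquad \mathcal G=E(\psi)-\int_X\psi\,\chi_\psi^n\ge0,\qquad \mathcal F=\mathcal H-\frac{\mathcal G}M.
\]
The functional $\mathcal F$ is a variant of the free energy form of the K-energy (cf. \cite{Ber}). Using $\Box\log(dV/\Omega)=-\tr\ric(\Omega)$ and $\partial_t\chi_\psi^n=M\partial_t(d\nu_t)$, we find
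\begin{align*}
\mathcal H'&=\int_X\big(R+|\nabla f|^2-\tr\ric(\Omega)\big)d\nu_t,\\
\mathcal G'&=M\int_X\Delta\psi\,d\nu_t=M\int_X(\tr\chi_\psi-\tr\chi)\,d\nu_t.
\end{align*}
By \eqref{chi} and \eqref{schw}, $\mathcal F'\le\int(R+|\nabla f|^2-\tr\chi_\psi)\,d\nu_t+C$. Apply $a\ge1+\log a$ to the eigenvalues of $\tau\chi_\psi$. Since $\chi_\psi^n\ge M\,d\nu_t$, this gives
\[
\tau\tr\chi_\psi\ge n+\log\frac{\tau^n\chi_\psi^n}{\omega^n}\ge n-f+\log M_0,\qquad M_0=\frac{M}{(2\pi)^nn!}=\frac{\sigma^{n+1}}{(n+1)!}.
\]
Therefore
\begin{equation}\label{Fprime}
\mathcal F'\le\frac{\cW(\nu_t,\tau)+n-\log M_0}{\tau}+C\le\frac{\mu_1+n-\log M_0}{\tau}+C.
\end{equation}

We bound $\mathcal F$ at both ends, independently of $t_1$. The density of $\nu_0$ is an average of the functions $K(y,T/2;\cdot,0)$, so $\mathcal F(0)\le\mathcal H(0)\le C$. At $t_1$, normalize $\sup\psi=0$, so that $-\int\psi\,\Omega\le C$. Jensen's inequality and \eqref{MT} give
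\[
-\int_X\psi\,d\nu_{t_1}\le\mathcal H+\log\int_Xe^{-\psi}\Omega\le\mathcal H+C-\frac{E(\psi)}M.
\]
Hence $\mathcal G\le M\mathcal H+C$, that is, $\mathcal F(t_1)\ge-C$. Integrating \eqref{Fprime},
\[
\mu_1\ge\log M_0-n-\frac{C}{\log(T/(T-t_1))}.
\]
Let $t_1\to T$ and then $\sigma\to1/\kappa$. The second inequality in the theorem follows from $\kappa\le(n+1)^3/2$ and $(n+1)!\le(n+1)^n$. \qed

\medskip

Put $A=1+8n\log(n+1)$ and choose $t_0<T$ with $\mu(g(t_0),T-t_0)>-A$. By continuity in $\sigma$ and monotonicity, there is $\sigma_0>0$ such that
\begin{equation}\label{A}
\mu(g(t),\sigma)\ge-A\qquad\text{whenever }t\ge t_0,\ \sigma>0,\ |t+\sigma-T|\le\sigma_0.
\end{equation}

\section{Estimates for $1$-forms on Ricci flow background}\label{forms}

Consider a closed Ricci flow, a base point $(x,t_1)$ and a scale $r_0$ with $\cW(\nu_{r_0},r_0)\ge-A$. Let $\alpha$ be a smooth time-dependent $1$-form, and put $\gamma=\partial_t\alpha+\Delta_d\alpha$. For $0<r\le r_0$ define
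\[
e(r)=\min_{\vartheta\in C^\infty(X)}\|\alpha-d\vartheta\|^2.
\]
The minimizing form $\hat\alpha=\alpha-d\vartheta$ is characterized by $\operatorname{div}_f\hat\alpha:=e^f\operatorname{div}(e^{-f}\hat\alpha)=0$. It is smooth in space and time. Put
\[
D(r)=\|d\alpha\|^2,\qquad G(r)=2\|\nabla\hat\alpha\|^2,\qquad \Gamma(r)=\int_0^r\|\gamma\|.
\]
The skew part of $\nabla\hat\alpha$ has squared norm $\frac12|d\alpha|^2$, so $D\le G$.

Along the Ricci flow the Ricci terms in the Bochner formula cancel, and
\[
\Box|\hat\alpha|^2=-2|\nabla\hat\alpha|^2+2\langle\hat\alpha,\gamma-d\Box\vartheta\rangle.
\]
Since $\hat\alpha$ is orthogonal to exact forms, \eqref{dual} gives
\begin{equation}\label{eprime}
e'(r)\ge G-2\sqrt e\,\|\gamma\|.
\end{equation}
It follows that $\sqrt{e(\rho)}\le\sqrt{e(r)}+\Gamma(r)$ for $\rho\le r$. Integrating \eqref{eprime} then gives
\begin{equation}\label{Dint}
\int_0^rD\le2\big(\sqrt{e(r)}+\Gamma(r)\big)^2.
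\end{equation}

On a smooth shrinker the Bochner formula gives $e\le rD$. The next lemma shows that this is stable under an error $\cS$ that is small only in $L^2$.

\begin{lemma}\label{ell}
Let $0<\ep\le1/3$ and $\delta=\frac\ep4e^{-2/\ep}$. If $2r\|\cS\|\le\delta$, then
\[
(1-\ep)\,e(r)\le rD(r)+\ep\,rG(r).
\]
\end{lemma}

\begin{proof}
We may assume $\|\hat\alpha\|=1$. For any $1$-form $Z$, integration by parts gives
\begin{multline*}
\int_X\big(\nabla_i\hat\alpha_j\nabla_jZ_i+(\ric_g+\nabla^2f)(\hat\alpha,Z)\big)\,d\nu_r\\
=\int_X\operatorname{div}_f\hat\alpha\,\operatorname{div}_fZ\,d\nu_r=0.
\end{multline*}
Take $L=e^{2/\ep}$, $N=(1+|\hat\alpha|^2/L^2)^{1/2}$ and $Z=\hat\alpha/N$. Then $\nabla_jZ_i=H_{ik}\nabla_j\hat\alpha_k$, where $H$ is symmetric with eigenvalues $N^{-1}$ and $N^{-3}$. So $0\le H\le I$.

Write $\nabla\hat\alpha=P+Q$ with $P$ symmetric and $Q$ skew. The matrix $PQ+QP$ is skew, so
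\[
\nabla_i\hat\alpha_j\nabla_jZ_i=\operatorname{trace}(P^2H)+\operatorname{trace}(Q^2H)\ge-|Q|^2=-\tfrac12|d\alpha|^2.
\]
Now $\ric_g+\nabla^2f=g/(2r)+\cS$ and $|Z|\le L$. Therefore
\begin{equation}\label{trunc}
\int_X\frac{|\hat\alpha|^2}{N}\,d\nu_r\le rD+2rL\|\cS\|\le rD+\frac\ep4.
\end{equation}
Where $|\hat\alpha|^2\le L$ we have $1-1/N\le1/(2L)\le\ep/4$. On the remaining set, \eqref{lsi} with $\phi=|\hat\alpha|$ and the bound $a\log a\ge-1$ give
\[
\int_{\{|\hat\alpha|^2>L\}}|\hat\alpha|^2\,d\nu_r\le\frac{2rG+1}{\log L}=\ep rG+\frac\ep2.
\]
Thus $1-\int|\hat\alpha|^2N^{-1}d\nu_r\le\ep rG+3\ep/4$. Adding \eqref{trunc} proves the lemma.
\end{proof}

Call $r\le r_0$ \emph{$\ep$-good} if $2r\|\cS\|\le\delta(\ep)$, and \emph{$\ep$-bad} otherwise. By \eqref{mono}, $\int_0^{r_0}(2r\|\cS\|)^2\,dr/r\le2A$. Hence
\begin{equation}\label{bad}
\int_{\{\ep\text{-bad}\}}\frac{dr}r\le\frac{2A}{\delta(\ep)^2}.
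\end{equation}

The first consequence applies when $D$ is already known to be bounded on average.

\begin{proposition}\label{large}
Let $c_0=4\,\delta(1/3)^{-2}$. For $0<r\le r_0$,
\[
\frac{e(r)}r\le e^{c_0A}\bigg(\sqrt{\frac r{r_0}}\,\frac{e(r_0)}{r_0}+\int_r^{r_0}\sqrt{\frac r\rho}\,\big(3D+2\rho\|\gamma\|^2\big)\frac{d\rho}\rho\bigg).
\]
\end{proposition}

\begin{proof}
Put $y=e/r$ and $\ep=1/3$. At good scales, Lemma \ref{ell} gives $G\ge2y-3D$. At all scales $G\ge0$ and $2\sqrt e\|\gamma\|\le y/2+2r\|\gamma\|^2$. By \eqref{eprime},
\[
ry'=e'-y\ge\big(\tfrac12-2\cdot\mathbf 1_{\rm bad}\big)y-3D-2r\|\gamma\|^2.
\]
Integrate this from $r$ to $r_0$ and use \eqref{bad}.
\end{proof}

The second consequence is a Morrey estimate. It needs no prior bound on $D$.

\begin{proposition}\label{small}
Let $0<\ep\le1/3$ and $r_1\le r_0$. Suppose that
\[
e(r_1)\le H^2r_1,\qquad \Gamma(r)\le H\sqrt{r_1}\,(r/r_1)^{(1-\ep)/2}\quad\text{for }r\le r_1.
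\]
Then $\int_0^rD\le C(A,\ep)H^2r_1(r/r_1)^{1-2\ep}$ for all $r\le r_1$.
\end{proposition}

\begin{proof}
By scaling, assume $r_1=1$. At good scales, Lemma \ref{ell} and $D\le G$ give $rG\ge(1-2\ep)e$. By \eqref{eprime}, the locally Lipschitz function $\sqrt e$ satisfies
\[
(\sqrt e)'\ge\Big(\frac12-\ep\Big)\frac{\mathbf 1_{\rm good}}r\sqrt e-\|\gamma\|
\]
almost everywhere. By \eqref{bad},
\[
\sqrt{e(r)}\le e^{A/\delta^2}r^{1/2-\ep}\Big(H+\int_r^1\rho^{\ep-1/2}\|\gamma\|\,d\rho\Big).
\]
Splitting into dyadic intervals, the last integral is at most $2H\sum_{j\ge0}2^{-j\ep/2}$. Now apply \eqref{Dint}.
\end{proof}

\section{Scalar curvature and distance estimates}\label{scal}

\subsection{The scalar curvature estimate}

Cover $Y$ by finitely many sets $V'$ from Lemma \ref{loc}. Let $(x,t_1)$ be a base point over one of them, with $\tau_1=T-t_1$ small. Put $r_0=t_1-t_0$. By \eqref{A}, $\cW(\nu_{r_0},r_0)\ge-A$.

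We apply Section \ref{forms} to $\alpha=d^cW$. Since $\Delta_d$ commutes with $d^c$, we have $\gamma=d^cq$ and $d\alpha=2(\beta-\theta')$. By \eqref{err},
\begin{equation}\label{comp}
D\le8\|\beta\|^2+Cr,\qquad 4\|\beta\|^2\le2D+Cr,\qquad \Gamma(r)\le Cr.
\end{equation}
By \eqref{beta} and \eqref{dual}, for $0<\rho<\rho'$,
\begin{multline}\label{Rid}
\int_\rho^{\rho'}\big(4\|\beta\|^2-n\big)\,dr\\
=(\tau_1+\rho)^2\int_XR\,d\nu_\rho-(\tau_1+\rho')^2\int_XR\,d\nu_{\rho'}.
\end{multline}
If $\tau_1\le\rho\le\rho'\le\min\{2\rho,r_0\}$, then \eqref{Rav} and $R\ge-C$ bound the right side by $4n\rho+C\rho^2$. Hence
\[
\int_\rho^{\rho'}\big(3D+2r\|\gamma\|^2\big)\frac{dr}r\le30n+C\rho.
\]
Also $e(r_0)/r_0\le C$, because $t_0$ is fixed. Summing over $\rho=2^j\tau_1$ in Proposition \ref{large}, we obtain, for $\tau_1$ small,
\begin{equation}\label{etau}
e(\tau_1)\le e^{c_0A}\big(103n+C\sqrt{\tau_1}\big)\tau_1\le104n\,e^{c_0A}\,\tau_1.
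\end{equation}
Now let $\rho\to0$ and $\rho'=\tau_1$ in \eqref{Rid}. By \eqref{Rav}, \eqref{comp} and \eqref{Dint},
\[
\tau_1^2R(x,t_1)\le3n\tau_1+4\big(\sqrt{e(\tau_1)}+C\tau_1\big)^2+C\tau_1^2.
\]
Since $R\ge-C$, we conclude that
\[
\Lambda\le420\,n\,e^{c_0A}\le(n+1)^{cn}
\]
for an absolute constant $c$. This is the first bound of Theorem \ref{main2}. \qed

\medskip

We record one more consequence. By \eqref{etau} and \eqref{comp}, Proposition \ref{small} applies with $r_1=\tau_1$ and $H=H(n)$. So for all $\tau_1$ below a threshold that does not depend on $\ep$,
\begin{equation}\label{morrey}
\int_0^r\|\beta\|^2\le C(n,\ep)\,\tau_1\,(r/\tau_1)^{1-\ep}\qquad(r\le\tau_1,\ \ep>0).
\end{equation}

\subsection{The distance estimate}

The bound for $\Delta h$ below is an integrated form of \cite[Lemma 3.1]{BZ}. The use of curves in the fibres follows \cite{JS2}.

Fix $t<T$, and let $h$ solve the heat equation on $X\times[t,T)$ with $|\nabla h|\le1$ at time $t$. Then
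\[
\Box|\nabla h|^2=-2|\nabla^2h|^2,\qquad \Box\Delta h=2\langle\ric_g,\nabla^2h\rangle,
\]
and in particular $|\nabla h|\le1$ at all later times. For a base point $(x,t_1)$ and $r=t_1-t$, \eqref{dual} gives
\[
2\int_0^r\|\nabla^2h\|^2\le1,\qquad 2\int_0^r\|\ric_g\|^2\le R(x,t_1)+C.
\]
Choose $\rho\le r$ at which $\|\nabla^2h\|^2\le1/(2r)$, and integrate $\Box\Delta h$ over $[0,\rho]$. This gives
\[
|\partial_th|(x,t_1)=|\Delta h|(x,t_1)\le\sqrt{\frac n{t_1-t}}+\sqrt{R(x,t_1)+C}.
\]
Hence $h(\cdot,t_1)$ converges uniformly as $t_1\to T$ to a function $h_T$, and
\[
|h_T-h(\cdot,t)|\le2\big(\sqrt n+\sqrt\Lambda+o(1)\big)\sqrt{T-t},
\]
where $o(1)\to0$ as $t\to T$, independently of $h$.

Let $\iota:\Sigma\to X$ be a holomorphic map from a compact Riemann surface into a fibre. The Dirichlet energy of $h(\cdot,t_1)\circ\iota$ is at most $2\int_\Sigma\iota^*\omega(t_1)=O(T-t_1)$. So $h_T\circ\iota$ is constant. The fibres are connected, and they are projective by the proof of Lemma \ref{pole}. Any two points of a fibre are therefore joined by a chain of curves, and $h_T$ is constant on fibres.

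Let $h(\cdot,t)$ approximate $d_t(x,\cdot)$. For $x'$ in the fibre through $x$ we get $d_t(x,x')\le4(\sqrt n+\sqrt\Lambda+o(1))\sqrt{T-t}$. This is the second bound of Theorem \ref{main2}. \qed

\section{Higher order estimates}\label{high}

Fix $t$ close to $T$ and put $\lambda=T-t$. In this section $\omega(s)$ denotes the rescaled flow $\lambda^{-1}\omega(t+\lambda s)$, $s\in[-4,0]$, and $\beta=\omega-(1-s)\ric(\omega)$. By Section \ref{scal} and \eqref{A}, there is $t_*<T$ such that the following hold for $t\ge t_*$.
\begin{itemize}
\item The hypotheses of Proposition \ref{bam} hold with a constant depending only on $n$.
\item At every base point with $s\in[-2,0]$, we have $\cW(\nu_r,r)\ge-A$ and $\int_0^r\|\beta\|^2\le C(n,\ep)r^{1-\ep}$ for $r\le1$ and $\ep>0$, by \eqref{morrey}.
\end{itemize}
From now on we use only these facts. All constants depend only on $n$ and the indices $k,m,p,\ep$ that occur.

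\begin{definition}
A tensor $S$ is \emph{tempered} on $[s_0,0]$ if, for all $m\ge0$ and $\ep>0$,
\[
|\nabla^mS|\le C\varrho^{-m-\ep}\qquad\text{on }X\times[s_0,0].
\]
\end{definition}

Sums, products and contractions of tempered tensors are tempered. If $S$ is tempered on $[s_0,0]$, where $s_0\ge-1$, then \eqref{rhoint} gives
\begin{equation}\label{temp}
\|S\|\le Cr^{-\ep/2},\qquad \|\nabla S\|\le Cr^{-(1+\ep)/2}\qquad(0<\ep\le1/2)
\end{equation}
at base points with $s\in[s_0/2,0]$, for $r\le|s_0|/2$. Both bounds are integrable in $r$.

\begin{lemma}\label{reg}
Let $-1\le s_0<0$, and let $h$ be a function that is tempered on $[s_0,0]$. Let $B$ be a closed real $(1,1)$-form with $\partial_sB=\ddbar(\tr B+h)$. Suppose that for every $\ep>0$ and every base point with $s\in[s_0/2,0]$,
\[
\int_0^r\|B\|^2\le Cr^{1-\ep}\qquad(r\le|s_0|/2).
\]
Then $B$ is tempered on $[s_0/4,0]$, with constants that also depend on $s_0$.
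\end{lemma}

\begin{proof}
Replacing $\varrho$ by a small multiple, we may assume $\varrho^2\le|s_0|/4$. Since $B$ is locally $\ddbar$-exact, the equation reads
\begin{equation}\label{hodgeB}
\partial_sB+\Delta_dB=\ddbar h.
\end{equation}
Let $s\in[s_0/2,0]$ and $\rho=\varrho(x,s)$. By Proposition \ref{bam}(4), we have $|\nabla^mh|\le C\rho^{-m-\ep}$ on $P(x,s)$. There is also a cutoff $0\le\zeta\le1$ with $\zeta(x,s)=1$, vanishing near the parabolic boundary of $P(x,s)$, such that $|\nabla\zeta|^2+|\Box\zeta|\le C\rho^{-2}$. The Bochner formula gives
\[
\Box|B|^2\le-2|\nabla B|^2+C|\Rm||B|^2+C|B||\nabla^2h|.
\]
Hence $\Box(\zeta^2|B|^2)\le C\rho^{-2}|B|^2+C\rho^{-2-2\ep}$. By \eqref{dual},
\[
|B|^2(x,s)\le C\rho^{-2}\int_0^{\rho^2}\|B\|^2+C\rho^{-2\ep}\le C\rho^{-2\ep}.
\]
Now let $s\in[s_0/4,0]$. The bound just proved gives $|B|\le C\rho^{-\ep}$ on all of $P(x,s)$. After rescaling by $\rho^{-2}$, this set has bounded geometry to all orders. Interior estimates for the linear system \eqref{hodgeB} give $|\nabla^mB|(x,s)\le C\rho^{-m-\ep}$.
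\end{proof}

For $k\ge1$ put
\[
B_k=\partial_s^k\omega=-\partial_s^{k-1}\ric(\omega),\qquad u_k=\partial_s^k\log\omega^n=-\partial_s^{k-1}R.
\]
Regard the $B_j$ as endomorphisms by means of $\omega$. Differentiating $\log\omega^n$ gives
\[
u_k=\tr B_k+h_k,
\]
where $h_k$ is a universal linear combination of traces of products $B_{j_1}\cdots B_{j_l}$ with $l\ge2$ and $j_1+\dots+j_l=k$. In particular $h_k$ involves only $B_1,\dots,B_{k-1}$. The flow equation gives $B_{k+1}=\ddbar u_k$. Consequently
\begin{equation}\label{tower}
\Box u_k=h_{k+1},\qquad \partial_sB_{k+1}=\ddbar(\tr B_{k+1}+h_{k+1}).
\end{equation}

\begin{proposition}\label{induct}
For every $k\ge1$, the form $B_k$ is tempered on $[-4^{-k},0]$.
\end{proposition}

\begin{proof}
By \eqref{beta}, Lemma \ref{reg} applies to $\beta$ with $h=0$ and $s_0=-1$. So $B_1=(\beta-\omega)/(1-s)$ is tempered on $[-1/4,0]$.

Suppose that $B_1,\dots,B_k$ are tempered on $[s_0,0]$, with $s_0=-4^{-k}$. Then so are $u_k$ and $h_{k+1}$. Take a base point with $s\in[s_0/2,0]$, and put $r_1=|s_0|/2$ and $\alpha=d^cu_k$. By \eqref{tower}, $\gamma=d^ch_{k+1}$. By \eqref{temp},
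\[
e(r_1)\le\|\nabla u_k\|^2\le C,\qquad \Gamma(r)\le Cr^{(1-\ep)/2}.
\]
Since $d\alpha=2B_{k+1}$, Proposition \ref{small} gives $\int_0^r\|B_{k+1}\|^2\le Cr^{1-2\ep}$ for $r\le r_1$ and all small $\ep$. By \eqref{tower} and Lemma \ref{reg}, $B_{k+1}$ is tempered on $[s_0/4,0]$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Let $k\ge1$. Take the base point $(x,0)$ and $r_1=4^{-k}/2$. By \eqref{tower} and Kato's inequality, $\Box|u_k|\le|h_{k+1}|$ and $\Box|\nabla u_k|\le|\nabla h_{k+1}|$ in the weak sense. By \eqref{dual},
\[
\big(|u_k|+|\nabla u_k|\big)(x,0)\le\int_X\big(|u_k|+|\nabla u_k|\big)\,d\nu_{r_1}+\int_0^{r_1}\big(\|h_{k+1}\|+\|\nabla h_{k+1}\|\big)\,dr.
\]
By Proposition \ref{induct} and \eqref{temp}, the right side is at most $C(n,k)$. Moreover $|B_k|^p\le C\varrho^{-3}$ at time $0$, so Proposition \ref{bam}(2) gives $\int_{B(x,0,1)}|B_k|^p\,dV\le C(n,k,p)$. Scaling back yields \eqref{m1} and \eqref{m2} with $k-1$ in place of $k$. The time $t_*$ was chosen independently of $k$ and $p$.
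\end{proof}

\section{Examples and further discussions}\label{further}

In the examples, $X$ is Fano and $\omega_0\in2\pi c_1(X)$. Then $T=1$, $Y$ is a point, the average of $\tau R$ is $n$, and
\[
\vol(X,g(t))=(4\pi\tau)^n\,\mathrm v,\qquad \mathrm v=(-K_X)^n/n!.
\]

\subsection{The entropy}

Testing $\cW$ with a constant function $f$ gives $\mu_\infty\le\log\mathrm v-n$. A smooth hypersurface of degree $n+1$ in $\PP^{n+1}$ has $(-K_X)^n=n+1$. This completes the proof of Theorem \ref{main3}.

\subsection{The scalar curvature and the diameter}

\begin{lemma}\label{voldiam}
In the Fano case, $\cD\ge4e^{-2}n\,\mathrm v^{1/n}$.
\end{lemma}

\begin{proof}
We use Wang's logarithmic Harnack inequality \cite{Wa} and include its proof. Let $d$ be the diameter at a time $t_1$ close to $T$, and put $r=d^2/(4n)$. Then $r\to0$ as $t_1\to T$. Let $\phi_t$ solve the heat equation starting from $K(x,t_1;\cdot,t_1-r)$ at time $t_1-r$.

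Given $x'$, let $z(t)$, $t\in[t_1-r,t_1]$, be a minimizing $g(t_1)$-geodesic of constant speed from $x$ to $x'$. Put
\[
\Psi(t)=\int_X\log\phi_t\,K(z(t),t_1;\cdot,t)\,dV,
\]
and let $I(t)$ be the same integral with $|\nabla\log\phi_t|^2$ in place of $\log\phi_t$. We have $\Box\log\phi=|\nabla\log\phi|^2$, and the squared gradient of a heat solution is a subsolution. Hence $\Psi'\ge I-|\dot z|\sqrt I\ge-|\dot z|^2/4$. By \eqref{Rav},
\[
\log\phi_{t_1}(x')\ge\Psi(t_1-r)-\frac{d^2}{4r}\ge-n\log(4\pi r)-2n.
\]
Since $R\ge-C$, we have $\int\phi_{t_1}dV\le e^{Cr}$. So $(4\pi(T-t_1))^n\mathrm v\le e^{Cr}(4\pi e^2r)^n$, and the lemma follows.
\end{proof}

It remains to find Fano manifolds of large degree. Like Debarre \cite{Deb}, we use iterated projective bundles. Write $n=3l+m$ with $m\in\{0,1,2\}$. Let $\mathcal P\subset\mathbb R^{3l}$ be defined by $y_{j,i}\ge0$, for $1\le j\le l$ and $1\le i\le3$, together with
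\[
\sum_iy_{1,i}\le4,\qquad \sum_iy_{j,i}\le1+3y_{j-1,1}\quad(j\ge2).
\]
The right sides are positive. So at each vertex exactly three of the four inequalities of each block are equalities, and the corresponding normals form a block triangular unimodular matrix. Every facet has lattice distance one from $(1,\dots,1)$. Thus $\mathcal P$ is, up to translation, the anticanonical polytope of a toric Fano manifold $X'$.

The polytope contains the box
\[
2^j\le y_{j,1}\le\tfrac76\,2^j,\qquad 0\le y_{j,2},\,y_{j,3}\le\tfrac16\,2^j.
\]
For $X=X'\times(\PP^1)^m$ we get
\[
\mathrm v=2^m\vol(\mathcal P)\ge6^{-n}\,2^{3l(l+1)/2}\ge6^{-n}\,2^{n(n-3)/6}.
\]
Lemma \ref{voldiam} gives $\cD\ge2^{n/6-4}n$. Since $\Lambda\ge n$, the distance estimate gives $\cD\le64\Lambda$, and so $\Lambda\ge2^{n/6-10}n$. This completes the proof of Theorem \ref{main2}. \qed

\subsection{Questions}

Our results stop short of the best possible statements in two respects.

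\begin{question}
Is $\Lambda\le c^n$ for an absolute constant $c$?
\end{question}

Theorem \ref{main3} is optimal in order, so a better lower bound for $\mu_\infty$ cannot remove the factor $\log n$ from the exponent.

\begin{question}
Does \eqref{m1} hold with $C(n,k)\le C(n)^{k+1}k!$, so that $R$ is analytic in time at the Type I scale?
\end{question}

The loss $\varrho^{-\ep}$ in Proposition \ref{induct} prevents us from reaching this, or the case $p=\infty$ of \eqref{m2}. The constants in Theorem \ref{main1} for the derivatives also depend on those of Proposition \ref{bam}, which are not explicit.

\end{document}
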